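# Non-uniqueness of Leray solutions and vortex asymptotics for two-dimensional micropolar flows without spin viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Leray solutions of the unforced two-dimensional micropolar equations with zero spin viscosity are not unique, although the fluid is viscous and all these solutions satisfy the energy equality. For every initial velocity in $H^1$, including zero, a dense set of initial micro-rotations generates a continuum of solutions. These micro-rotations lie in $L^p$ for all $2\le p<\infty$, whereas bounded ones give uniqueness. The proof rests on an instability cascade that survives arbitrary log-Lipschitz perturbations of the velocity. It also shows that non-uniqueness is dense in every $L^p$, $p<\infty$, for the Euler vorticity equation. Finally, every micropolar flow with vorticity and micro-rotation in $L^1\cap L^2$ converges to the Lamb–Oseen vortex determined by its circulation and the kinematic viscosity alone.

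## 1. Introduction

The micropolar equations on $\mathbb R^2$ are

$$
\begin{aligned}
\partial_tu+u\cdot\nabla u+\nabla p&=(\mu+\chi)\Delta u-2\chi\nabla^\perp h,&\operatorname{div}u&=0,\\
\partial_th+u\cdot\nabla h&=\gamma\Delta h+2\chi\omega-4\chi h,&\omega&=\operatorname{curl}u,
\end{aligned}\tag{1.1}
$$

with $\mu,\chi>0$ and spin viscosity $\gamma\ge0$. A *Leray solution*, or finite energy solution, is a distributional solution such that $u,h$ are bounded and weakly continuous from $[0,\infty)$ to $L^2$, and $\nabla u,\sqrt\gamma\,\nabla h\in L^2(\mathbb R_+\times\mathbb R^2)$. We write $\nu=\mu+\chi$ and $K(x)=x^\perp/(2\pi|x|^2)$.

### Known results

For $\gamma>0$, Leray solutions are unique, as for the two-dimensional Navier–Stokes equations [Lu]. For $\gamma=0$, Dong and Zhang [DZ] proved that data in $H^s$, $s>2$, generate a unique global $H^s$ solution. See [Xu] for rougher data and [LW] for bounded domains.

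Brandolese, Busuioc, Iftimie and Perusato [BBIP] constructed Leray solutions for $\gamma=0$ and all $L^2$ data. They proved that every Leray solution satisfies the energy equality. Under further assumptions on the data, they found linear large-time profiles that depend only on $\mu$.

This leaves two questions for $\gamma=0$. Are Leray solutions unique? Does $\mu$ alone govern the large-time behaviour at nonzero circulation, where the nonlinearity is not of lower order? For Navier–Stokes, that regime is described by the theorem of Gallay and Wayne [GW].

For the Euler equations with $L^p$ vorticity, non-uniqueness was proved with a force by Vishik [Vi], and without force for $p$ near $1$ in [BCK]. Recent preprints of Choi [Ch], Coiculescu [Co] and Hou, Qin, Song and Zhang [H1, H2] treat all finite $p$ without force, for specially constructed data; see also [Hx]. Viscous results include [H3] for unforced three-dimensional Navier–Stokes and [AC] for the forced two-dimensional hypodissipative equations.

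### New results

From now on $\gamma=0$.

**Theorem A (non-uniqueness).** There are compactly supported functions $\xi^{(n)}$, smooth outside the origin and tending to $0$ in every $L^p$, $1\le p<\infty$, and every $H^s$, $s<1$, with the following property.

Let $\mu,\chi>0$, let $u_0\in H^1$ be divergence free, and let $h_b\in L^2\cap L^\infty$. If $n$ is large enough, then for every $T>0$ the datum
$$\Big(u_0,\ h_b+\frac{\nu}{2\chi}\,\xi^{(n)}\Big)$$
has a continuum of Leray solutions whose velocities are pairwise distinct on $[0,T]$. They all satisfy the energy equality and $h\in L^\infty(\mathbb R_+;L^p)$ for $2\le p<\infty$.

**Theorem B (sharpness).** If $u_0\in H^1$ is divergence free and $h_0\in L^2\cap L^\infty$, there is exactly one Leray solution. The data with more than one Leray solution form a dense meagre subset of $L^2_\sigma\times L^2$.

Thus, for $u_0\in H^1$, the uniqueness threshold for $h_0$ is $p=\infty$ on the Lebesgue scale and $s=1$ on the Sobolev scale. The endpoint $h_0\in H^1$ is not decided here.

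**Theorem C (large time).** Let $(u,h)$ solve (1.1) in vorticity form, with $u=K*\omega$ and with $\omega,h\in L^\infty_{\rm loc}([0,\infty);L^1\cap L^2)$ weakly continuous in $L^2$. Put $\Gamma=\int\omega(0)$ and $\mathcal G_t(x)=(4\pi\mu t)^{-1}e^{-|x|^2/4\mu t}$. Then, for $1\le p\le2$,
$$\lim_{t\to\infty}t^{1-1/p}\big(\|\omega(t)-\Gamma\mathcal G_t\|_p+\|2h(t)-\Gamma\mathcal G_t\|_p\big)=0 .$$

Neither smallness nor uniqueness is assumed.

**Theorem D (Euler).** Let $\omega_b\in L^1\cap L^\infty$. If $n$ is large enough, then for every $T>0$ the equation $\partial_t\omega+(K*\omega)\cdot\nabla\omega=0$ has a continuum of weak solutions with datum $\omega_b+\xi^{(n)}$ that are pairwise distinct on $[0,T]$. They belong to $L^\infty(\mathbb R_+;L^p)$ for all $1\le p<\infty$.

### Method and credit

At small scales, (1.1) behaves like the Euler equation with an additional log-Lipschitz velocity. We use a chain of unstable vortices in which each vortex excites the next larger one.

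Such cascades underlie [Ch, H1, H2]. The closest is [H2], which also uses the two-layer vortex of [CFMS], transfer through the quadrupole moment, alternating signs and nearly equal consecutive time scales. Those three papers compare a triggered solution with a quiet one. In our setting the additional velocity disturbs every vortex, so no quiet solution is at hand.

There are two new ingredients. First, Theorem 4.1 shows that the cascade persists under *any* log-Lipschitz perturbation, without symmetry. Second, we distinguish solutions by a phase whose *winding number* is transmitted through all scales. This replaces the quiet solution and yields both density and a continuum of solutions. No result of these Euler preprints is used.

Theorem B adapts Yudovich's method [Yu]. For generic uniqueness for Euler, see [Ga].

## 2. A two-component form of the equations

Put
$$g=\frac{2\chi}{\nu}h,\qquad \theta=\omega-g,\qquad a=\frac{4\chi^2}{\nu},\qquad b=\frac{4\chi\mu}{\nu}.$$
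The unknown $\theta$ goes back to [DZ]. The vorticity equation is $\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\theta$, and

$$
\partial_tg+u\cdot\nabla g=a\theta-bg,\qquad
\partial_t\theta+u\cdot\nabla\theta=\nu\Delta\theta-a\theta+bg .\tag{2.1}
$$

Vorticity is therefore exchanged between a component that diffuses and one that does not. At equilibrium the diffusing fraction is $b/(a+b)=\mu/\nu$. This explains the effective viscosity $\mu$.

**Lemma 2.1.** Let $u\in L^2(0,T;L^4)$ be divergence free, with $\nabla u\in L^2_{t,x}$. Then solutions in $L^2_{t,x}$ of the Cauchy problem for $\partial_tf+u\cdot\nabla f=\kappa\Delta f$, $\kappa\ge0$, are unique. The same holds for the linear system (2.1).

*Proof.* Suppose $f(0)=0$. By the commutator lemma [DL], the mollification $f_\delta$ solves the equation up to an error tending to $0$ in $L^1_{t,x}$. Multiplying by $f_\delta(1+f_\delta^2)^{-1/2}$ gives $\int\big(\sqrt{1+f_\delta^2}-1\big)\,dx\to0$, so $f=0$. Duhamel's formula and Grönwall's lemma give the statement for the system. ∎

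Consequently, if $g_0,\theta_0\in L^2$, then $(g,\theta)$ is the weak limit, at each time, of the solutions of (2.1) with mollified drift and data. A priori upper bounds may thus be proved as for smooth solutions.

Adding the $L^p$ estimates for the two equations gives
$$\|g(t)\|_p+\|\theta(t)\|_p\le\|g_0\|_p+\|\theta_0\|_p,\qquad p=1,2.\tag{2.2}$$
By Nash's argument [Na], the propagator of $\partial_t+u\cdot\nabla-\nu\Delta$ maps $L^2$ to $L^\infty$ with norm at most $C(t-t')^{-1/2}$, independently of $u$. Duhamel's formula, with the damping factor $e^{-a(t-t')}$, yields
$$\|\theta(t)\|_\infty\le C(1+t^{-1/2})(\|g_0\|_2+\|\theta_0\|_2).\tag{2.3}$$
Suppose that $g_0=g_b+\xi(0)$ and that $\xi$ is transported by $u$. Then $g-e^{-bt}\xi$ solves the first equation of (2.1) with datum $g_b$. Hence
$$\|g(t)-e^{-bt}\xi(t)\|_{L^2\cap L^\infty}\le\|g_b\|_{L^2\cap L^\infty}+C(\|g_0\|_2+\|\theta_0\|_2).\tag{2.4}$$

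We also use the usual **compactness property**, which follows from the energy equality as in [BBIP, proof of Theorem 2.6]. If the data of a sequence of Leray solutions converge in $L^2$, then a subsequence converges to a Leray solution with the limiting datum. The convergence holds in $C([0,T];L^2_{\rm weak})$ for every $T$, and the velocities converge strongly in $L^2_{\rm loc}([0,\infty)\times\mathbb R^2)$.

## 3. One unstable vortex

Identify $\mathbb R^2$ with $\mathbb C$, write $y=re^{i\vartheta}$ and $B_R=B(0,R)$, and set
$$M_n(f)=\int\bar y^{\,n}f(y)\,dy.$$
For a radial $H\in C_c^\infty(B_2)$ of mean zero, the velocity $U=K*H=\Omega(r)y^\perp$ vanishes outside $B_2$. Define
$$LW=-U\cdot\nabla W-(K*W)\cdot\nabla H .$$
Let $\mathcal H$ be the space of distributions in $\dot H^{-1}$ supported in $\overline{B_3}$, with norm $\|K*W\|_2$. The space of mean-zero $L^2$ functions supported in $\overline{B_3}$ embeds compactly in $\mathcal H$.

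**Lemma 3.1.** There exist such an $H$, a number $\lambda$ with $\sigma:=\operatorname{Re}\lambda\in(\frac14,\frac13)$, a function $\Phi\in C_c^\infty(B_2)$ with angular dependence $e^{2i\vartheta}$, and $\varphi\in C^\infty(\mathbb R^2)$ with the following properties. Write $\ell(W)=\int\varphi W$.

1. $L\Phi=\lambda\Phi$, $\ell(\Phi)=1$, $\ell(\bar\Phi)=0$, and $\ell(LW)=\lambda\ell(W)$ for all $W\in C_c^\infty(\mathbb R^2)$.
2. $\beta:=M_2(\Phi)\ne0$, and $\varphi(y)=\beta'y^{-2}$ for $|y|\ge2$, with $\beta'\ne0$.
3. For real $W\in\mathcal H$ and $\tau\ge0$,
$$\|e^{\tau L}W\|_{\mathcal H}\lesssim e^{\sigma\tau}\|W\|_{\mathcal H},\qquad
\big\|e^{\tau L}\big(W-2\operatorname{Re}(\ell(W)\Phi)\big)\big\|_{\mathcal H}\lesssim e^{\tau/5}\|W\|_{\mathcal H}.$$

*Proof.* Let $\psi_\delta=\delta^{-1}\psi(\cdot/\delta)$, where $\psi$ is a smooth probability density, positive exactly on $(-1,1)$. Define $H$, vanishing for large $r$, by
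$$H'(r)=-3\psi_\delta(r-1)+b_\delta\psi_\delta(r-\sqrt3),$$
where $b_\delta$ is chosen so that $\int r^2\,dH=0$. Then $H$ has mean zero and $b_\delta\to1$ as $\delta\to0$. We shall fix $\delta$ small.

*Reduction to eigenvalues.* The flow of $U$ has Lipschitz constant $O(1+|\tau|)$, so the transport group grows at most linearly on $\mathcal H$. The second term of $L$ is compact on $\mathcal H$. By [EN, IV.2.12 and V.3.1], the spectrum in $\{\operatorname{Re}\ge\frac15\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the complementary spectral subspace the semigroup is $O(e^{\tau/5})$.

The generalized eigenspaces split into angular modes. On mode $0$ we have $L=0$, and negative modes are conjugates of positive ones. For $n\ge1$, put $\mathsf G_n(r,r')=(\min(r,r')/\max(r,r'))^n$. Then
$$L(we^{in\vartheta})=-i\Big(n\Omega w+\frac{H'}{2r}\int_0^\infty\mathsf G_n(r,r')w(r')r'\,dr'\Big)e^{in\vartheta}.\tag{3.1}$$
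If $\operatorname{Re}\lambda>0$, we may divide by $\lambda+in\Omega$. Induction along a Jordan chain shows that generalized eigenfunctions have the form $w=H'f/r$ with $f\in L^2(|dH|)$. In terms of $f$, the operator $L$ is $-i\mathcal T_n$, where
$$\mathcal T_nf=n\Omega f+\tfrac12\int\mathsf G_n(\cdot,r')f(r')\,dH(r').$$

*Modes $n\ge3$.* The skew-adjoint part of $\mathcal T_n$ on $L^2(|dH|)$ only couples the two layers. Its norm is at most
$$\tfrac12\sqrt{3b_\delta}\,\Big(\frac{1+\delta}{\sqrt3-\delta}\Big)^3,$$
which tends to $\frac16<\frac15$. These modes contribute no eigenvalue with real part at least $\frac15$.

*Modes $n=1,2$.* Rescale each layer to $(-1,1)$, so that $\mathcal T_n$ acts on $L^2(\psi)\oplus L^2(\psi)$. As $\delta\to0$ it converges in operator norm. On pairs of mean-zero functions the limit is $\operatorname{diag}(n,0)$. On pairs of constants it is
$$\begin{pmatrix}-\frac12&\frac1{2\sqrt3}\\-\frac{\sqrt3}2&\frac12\end{pmatrix}\quad(n=1),\qquad
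\begin{pmatrix}\frac12&\frac16\\-\frac12&\frac12\end{pmatrix}\quad(n=2).$$
The first matrix is nilpotent. The second has eigenvalues $\frac12\pm\frac i{2\sqrt3}$, with eigenvectors $(1,\pm i\sqrt3)$.

For small $\delta$, the only spectrum with imaginary part at least $\frac15$ is therefore a simple eigenvalue $c$ of $\mathcal T_2$. We have $c\to\frac12+\frac i{2\sqrt3}$, and the eigenfunction can be normalized so that $f\to(1,i\sqrt3)$. Set $\lambda=-ic$ and $\Phi=r^{-1}H'fe^{2i\vartheta}$. The eigenvalues of $L$ in $\{\operatorname{Re}\ge\frac15\}$ are exactly $\lambda$ and $\bar\lambda$, and both are simple. Moreover,
$$\int r^2f\,dH\to-3+3\sqrt3\,i,\qquad\int f^2\,dH\to-6 .\tag{3.2}$$

Extend $f$ to all $r>0$ by $(c-2\Omega)f=\frac12\int\mathsf G_2(\cdot,r')f\,dH$. Multiplied by $e^{-2i\vartheta}$, the right side is a multiple of the Newtonian potential of $r^{-1}H'fe^{-2i\vartheta}$. Elliptic regularity shows that $fe^{-2i\vartheta}$ is smooth. Put
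$$\varphi=fe^{-2i\vartheta}\Big/\Big(2\pi\int f^2\,dH\Big).$$
Property 1 follows from (3.1) and the symmetry of $\mathsf G_2$. Property 2 follows from (3.2). The spectral projection for $\lambda$ is $W\mapsto\ell(W)\Phi$, which gives property 3. ∎

The next lemma combines a weak and a strong norm, in the spirit of [BGS].

**Lemma 3.2.** Let $V$ be smooth and divergence free. Suppose that $H+W$ is transported by $K*(H+W)+V$, that $\operatorname{supp}W\subset\overline{B_3}$, and that $W(0)=2\operatorname{Re}(\alpha_0\Phi)$ with $|\alpha_0|\le1$. Put $X=\|W\|_2$, $v=\|V\|_{L^\infty(B_3)}$ and $\alpha=\ell(W)$. Then
$$X(\tau)\lesssim|\alpha_0|e^{\sigma\tau}+\int_0^\tau e^{\sigma(\tau-\tau')}(v+X^{3/2})\,d\tau',\tag{3.3}$$
$$|M_2(W)-\beta\alpha|(\tau)\lesssim\int_0^\tau e^{(\tau-\tau')/5}(v+X^{3/2})\,d\tau',\tag{3.4}$$
$$|\alpha'-\lambda\alpha+\ell(V\cdot\nabla H)|\lesssim vX+X^{3/2},\tag{3.5}$$
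$$\operatorname{supp}W(\tau)\subset B_R,\qquad R=2+C\int_0^\tau(v+X^{1/2})\,d\tau'.\tag{3.6}$$

*Proof.* Transport gives $\int W=0$ and $\|W\|_\infty\lesssim1$. Hence $\|K*W\|_\infty\lesssim\|W\|_4\lesssim X^{1/2}$. This proves (3.6), since $U$ is tangent to circles. Next,
$$\partial_\tau W=LW-\operatorname{div}(VH)-\operatorname{div}\big((V+K*W)W\big).$$
The last two terms have $\mathcal H$ norms $O(v)$ and $O(vX+X^{3/2})$. Applying $\ell$ gives (3.5). Duhamel's formula and Lemma 3.1 give (3.4), and bound $\|W\|_{\mathcal H}$ by the right side of (3.3). Finally, the $L^2$ transport estimate gives $X'\lesssim\|W\|_{\mathcal H}+v$. Integrating this proves (3.3). ∎

## 4. A robust cascade

Let $\rho\in(1,2)$ and $\delta_N\to0$ be specified below. Put
$$r_j=\frac1{j!},\qquad x_j=-10\sum_{l\ge j}r_l,\qquad
\xi_j^0(x)=(-\rho)^jH\Big(\frac{x-x_j}{r_j}\Big).$$
Fix $k_0<N$. For a *seed* $\zeta\in S^1$, modify $\xi_N^0$ by replacing $H$ with $H+2\delta_N\operatorname{Re}(\zeta\Phi)$.

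A family $(u^\zeta)_{\zeta\in S^1}$ of divergence-free fields on $[0,T]\times\mathbb R^2$ is a *$\Lambda$-admissible loop* if the following hold.

- Each $u^\zeta$ lies in $C([0,T];C_b^r)$ for every $r$, and $\zeta\mapsto u^\zeta$ is continuous into $L^1(0,T;L^\infty)$.
- If $\xi_j=\xi_j^\zeta$, $k_0\le j\le N$, are transported by $u^\zeta$ from the above data, then $\mathbf e=u^\zeta-K*\sum_j\xi_j$ satisfies
$$|\mathbf e(t,x)-\mathbf e(t,x')|\le\Lambda t^{-1/2}|x-x'|\log\big(2+|x-x'|^{-1}\big).\tag{4.1}$$

No equation is imposed on $\mathbf e$. Define the translation-invariant quantity
$$Y(f)=\iint(\bar x-\bar x')^2f(x)\,|f(x')|\,dx\,dx'.$$

**Theorem 4.1.** One can choose $\rho$ and $(\delta_N)$ so that the following holds for all $\Lambda,T>0$ and all $k_0$ large enough in terms of $\Lambda,T$. For every even $k\ge k_0$ there are $c_k>0$ and $t_k^*\in(0,T]$, with $t_k^*\to0$ as $k\to\infty$, such that for all large $N$ and every $\Lambda$-admissible loop, the curve
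$$\zeta\mapsto Y\big(\xi_k^\zeta(t_k^*)\big)$$
stays in $\{|Y|\ge c_k\}$ and has winding number one about $0$.

### 4.1. Parameters and frames

We choose, in order, $C_1$ large, $\eta$ small with $C_1^3\eta\le1$, $\varepsilon$ small with $\varepsilon\le\eta$, an integer $J$ large, and $k_0$ large. Only $k_0$ depends on $\Lambda,T$. Constants in $\lesssim$ and $O(\cdot)$ depend only on the objects of Lemma 3.1. The symbol $o(1)$ denotes a quantity tending to $0$ as $k_0\to\infty$, uniformly in $k\ge k_0$, $N$, the loop, the seed and time. Set
$$\rho=\frac1{1-\varepsilon},\qquad\sigma'=\sigma\Big(1-\frac\varepsilon2\Big),\qquad\beta_*=-3\cdot10^{-4}\beta\beta',$$
$$\delta_k=\frac{|\beta_*|\eta}{\varepsilon(k+1)^4},\qquad S_k=\frac1\sigma\log\frac{2\eta}{\delta_k}.$$
Since $\frac14<\sigma<\frac13$, we have $12\log k+6\le S_k\le16\log k$ for $k\ge k_0$.

Write $\xi_{\ge j}=\sum_{l=j}^N\xi_l$. For $k_0\le j\le N+1$, define centres by
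$$\dot z_j=(u-K*\xi_{\ge j})(t,z_j),\qquad z_j(0)=x_j .$$
By Grönwall's lemma, $\xi_j$ and $z_j$ depend continuously on the seed, uniformly in time and space.

Let $\mathcal C$ denote complex conjugation. *Frame $j$* has time $\rho^jt$ and position $y$ given by $x=z_j+r_j\mathcal C^jy$. In this frame vorticities are divided by $(-\rho)^j$, and velocities are transformed by $\rho^{-j}r_j^{-1}\mathcal C^j$. These changes preserve the Biot–Savart law.

Let $H+W_j$, $\Xi_j$, $d_j$ and $O_j$ be the expressions in frame $j$ of $\xi_j$, $\xi_{\ge j}$, $z_{j+1}$ and $u-K*\xi_{\ge j}-\dot z_j$, respectively. Then
$$\Xi_j=H+W_j+\Theta_j,\qquad\Theta_j(y)=-\rho\,\Xi_{j+1}\big((j+1)\overline{(y-d_j)}\big).\tag{4.2}$$
Both $H+W_j$ and $\Xi_j$ are transported by $K*\Xi_j+O_j$. Thus Lemma 3.2 applies to $W_j$ with $V=K*\Theta_j+O_j$. We denote the corresponding norms by $X_j,v_j$. Also,
$$d_j'=\big(K*(H+W_j)+O_j\big)(d_j),\qquad d_j(0)=10 .\tag{4.3}$$
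Conservation of $L^p$ norms and (4.2) give, at all times,
$$\int\Xi_j=0,\qquad\|\Xi_j\|_1+\|\Xi_j\|_4+\|K*\Xi_j\|_\infty\lesssim1.\tag{4.4}$$

### 4.2. The induction

**Proposition 4.2.** Put $t_{N+1}=0$. For $k_0\le k\le N$ there are continuous functions $t_k,\zeta_k$ of the seed such that
$$S_k-5\le\rho^k(t_k-t_{k+1})\le S_k,\qquad|\zeta_k|=\eta,$$
and $\zeta_k$ has winding number one. For $0\le t\le t_k$, with $\tau=\rho^k(t-t_k)$, we have $\operatorname{supp}\Xi_k\subset B_{12}$ and
$$
\begin{aligned}
|M_1(\Xi_k)|&\le k^{-3/2}e^{\sigma'\tau},\\
|M_2(\Xi_k)-\beta\zeta_ke^{\lambda\tau}|&\le e^{3\sigma\tau/2}+\varepsilon e^{\sigma'\tau},\\
|M_n(\Xi_k)|&\le12^ne^{\sigma'\tau}\qquad(n\ge3).
\end{aligned}\tag{4.5}
$$

*Proof.* We use downward induction on $k$. The argument includes the case $k=N$, in which $\Xi_{k+1}=0$ and we set $\zeta_{k+1}=0$. Write
$$q=\frac1{k+1},\qquad s=\rho^k(t-t_{k+1}),\qquad s_-=-\rho^kt_{k+1},\qquad S=S_k,$$
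$$E(s)=\delta_ke^{\sigma s},\qquad D(s)=\min(1,e^{-s/20}).$$
We work on $s_-\le s\le S$, an interval that starts at $t=0$. On it $E\le2\eta$, and
$$\rho^kt\le S-s_-\le16\sum_{l\ge k}\rho^{k-l}\log l\le C_\varepsilon\log k .\tag{4.6}$$
In particular $t\le T$. If $k<N$, then $s_-\le-6\log k$.

The field $\mathbf e$ will enter through $\mathcal N(s)=\Lambda k^3\rho^{-k}t^{-1/2}$. By (4.6), $\int_{s_-}^S\mathcal N\le\rho^{-k/3}$. On the other hand, $e^{\sigma(S-s_-)}$ and $1/E$ are bounded by fixed powers of $k$. Therefore
$$e^{\sigma(S-s_-)}\int_{s_-}^S\mathcal N\le k^{-J-2}E(s)\qquad(s_-\le s\le S).\tag{4.7}$$
This is the source of robustness: the perturbation is exponentially small in $k$, and it has time to be amplified only polynomially.

Put $w_j=k^{-\min(k-j,J)}$ for $j\le k$. We make the bootstrap assumptions
$$\operatorname{supp}W_j\subset\overline{B_3},\quad|d_j-10|\le1\quad(j\le k),\qquad\operatorname{supp}\Xi_{k+1}\subset\overline{B_{1/(2q)}},\tag{B1}$$
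$$X_k\le C_1E,\qquad X_j\le w_jE\quad(j<k).\tag{B2}$$
They hold strictly at $t=0$. Steps 1–3 improve them on any interval $[s_-,s]\subset[s_-,S]$ where they hold, so they hold up to $S$.

**Step 1: the larger vortices.** By (B1), for $l<j\le k+1$ the ball $B_j$ of frame $j$ lies in the ball $B(d_l,1)$ of frame $l$. On the latter ball $U=0$, and the derivatives of $K*W_l$ are $O(X_l)$.

Let $P_j$ be the contribution of the vortices $l<j$ to $O_j$. On $B_j$ we obtain
$$P_j(0)=0,\qquad|\nabla P_j|+j|\nabla^2P_j|\lesssim G_j:=\sum_{l<j}\rho^{l-j}X_l,\qquad|O_j-P_j|\le\rho^{k-j}\mathcal N .\tag{4.8}$$
The last bound follows from (4.1) and $j\log(2+(j-1)!)\le k^3$. By (B2),
$$G_k\le\frac E{\varepsilon k},\qquad G_{k+1}\lesssim C_1E,\qquad
\rho^{j-k}G_j\le\frac{k^{-1}+\rho^{-J}}{\varepsilon}\,w_jE\quad(j<k).\tag{4.9}$$
For the last inequality, use $w_l\le w_j/k$ when $j>k-J$, and $\rho^{j-k}\le\rho^{-J}$ otherwise.

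Since $K$ is odd, $\int\Xi_j\,(K*\Xi_j)=0$. Hence only $O_j$ changes $M_1(\Xi_j)$. If $j\in\{k,k+1\}$ and $\operatorname{supp}\Xi_j\subset B_R$ with $R\le j$, Taylor expansion of $P_j$ gives
$$|\partial_sM_1(\Xi_j)|\lesssim G_j|M_1(\Xi_j)|+G_jR^2/j+\mathcal N.\tag{4.10}$$

**Step 2: the smaller vortices.** Define
$$m(s)=\sum_{n\ge1}q^{n+2}|M_n(\Xi_{k+1})|.$$
Let $\tilde m$ be the same sum with $M_2$ replaced by $M_2-\beta\zeta_{k+1}e^{\lambda\rho s}\mathbf 1_{s\le0}$. For $s\le0$, the induction hypothesis gives
$$\tilde m\le q^4\big(e^{3\sigma\rho s/2}+2\varepsilon e^{\sigma'\rho s}\big).$$

For $s>0$ we only need to confine the smaller vortices. By (4.4) and (4.8), particles of $\Xi_{k+1}$ satisfy $|\partial_sy|\lesssim1+G_{k+1}|y|+\mathcal N$. Since $\int G_{k+1}\lesssim C_1\eta\le1$, their distance from the origin is at most $R(s)\lesssim1+s$. As $S\le16\log k$, this improves the last condition in (B1).

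Now (4.10) gives $|M_1|\lesssim q(1+s)^2$, and (4.4) gives $|M_n|\lesssim R^n$. Thus
$$m=\tilde m\lesssim q^4(1+s)^2\qquad(s>0).$$
Since $\sigma'\rho-\sigma=\sigma\rho\varepsilon/2$, these bounds imply
$$\int_{s_-}^Se^{-\sigma s}\tilde m\,ds\lesssim q^4,\qquad
\int_{s_-}^Se^{-\sigma s}m\,ds\lesssim\delta_k,\qquad m\lesssim ED .\tag{4.11}$$
Until the bootstrap is closed, the integrals are restricted to the bootstrap interval. The constants do not depend on $\varepsilon$ or $\eta$.

If $F$ is holomorphic near $\overline{B(d_k,1)}$, then (4.2) gives
$$\int F\Theta_k=-\rho\sum_{n\ge1}\frac{F^{(n)}(d_k)}{n!}\,q^{n+2}M_n(\Xi_{k+1}).\tag{4.12}$$
Apply this to the Cauchy kernel and to $F=y^n$, recalling that $\Theta_k$ is real. We obtain
$$|K*\Theta_k(y)|\lesssim\frac m{|y-d_k|^2}\quad(|y-d_k|\ge2),\qquad|M_n(\Theta_k)|\lesssim12^nm .\tag{4.13}$$

**Step 3: closing the bootstrap.** By (4.8) and (4.13), $v_k\lesssim m+G_k+\mathcal N$. Use (3.3) with (4.6), (4.7), (4.9) and (4.11). The initial term is present only for $k=N$, and then equals $E$. This gives
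$$X_k\lesssim\big(1+o(1)+C_1^{3/2}\eta^{1/2}\big)E\lesssim E.$$
Choosing $C_1$ large yields $X_k\le C_1E/2$.

Let $j<l\le k$. A point of $B_3$ in frame $j$ has $|y|\ge5r_j/r_l$ in frame $l$. There $U=0$ and $|K*W_l|\lesssim X_l|y|^{-2}$, because $W_l$ has mean zero. Together with (4.13), this gives
$$\|K*\Theta_j\|_{L^\infty(B_3)}\lesssim C_1E\sum_{l=j+1}^k\rho^{l-j}(r_l/r_j)^3w_l=o(1)\,w_jE .$$
Here we used $\rho\,l^{-3}w_l/w_{l-1}\le4k_0^{-2}$. Now (3.3), (4.7) and (4.9) give
$$X_j(s)\lesssim\rho^{j-k}\int_{s_-}^se^{\sigma(1-\varepsilon)(s-s')}(v_j+X_j^{3/2})\,ds'
\lesssim\big(\varepsilon^{-2}\rho^{-J}+o(1)\big)w_jE(s).$$
Choosing $J$ large yields $X_j\le w_jE/2$.

For all $j\le k$ we have obtained $\rho^{j-k}(v_j+G_j)\lesssim E+\mathcal N$ and $X_j\lesssim E$. By (3.6) and (4.3),
$$\operatorname{supp}W_j\subset B_{2+C\eta^{1/2}},\qquad|d_j(s)-10|\lesssim E(s).\tag{4.14}$$
For small $\eta$, this closes the bootstrap.

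**Step 4: transmission of the phase.** Put $\alpha=\ell(W_k)$. Since $U$ vanishes on the support of $\Theta_k$,
$$f:=-\ell\big((K*\Theta_k)\cdot\nabla H\big)=\ell(L\Theta_k)=\lambda\beta'\int y^{-2}\Theta_k .$$
By (3.5),
$$|\alpha'-\lambda\alpha-f|\lesssim E/(\varepsilon k)+\mathcal N+E^{3/2}.\tag{4.15}$$
For $s\le0$, (4.14) gives $d_k=10+o(1)$. Hence (4.12) yields $|f|\lesssim m$ and
$$f=\lambda\rho\beta_*q^4\zeta_{k+1}e^{\lambda\rho s}(1+o(1))\mathbf 1_{s\le0}+O(\tilde m).$$

If $k=N$, put $Z=\delta_N\zeta$. If $k<N$, put $Z=\int_{s_-}^Se^{-\lambda s}f\,ds$. In the latter case, $\rho/(\rho-1)=1/\varepsilon$, $s_-\le-6\log k$ and (4.11) give
$$Z=\frac{\beta_*q^4}{\varepsilon}\,\zeta_{k+1}\big(1+O(\varepsilon/\eta)+o(1)\big).\tag{4.16}$$
The resonant factor $1/\varepsilon$ makes the contribution of $s\le0$ dominate whatever the smaller vortices do later. Choose $\varepsilon$, and later $k_0$, so that the relative error is at most $\frac12$.

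In both cases $Z$ is continuous in the seed, has winding number one, and satisfies $\frac12\delta_k\le|Z|\le\frac32\delta_k$. Define
$$s_+=\sigma^{-1}\log(\eta/|Z|),\qquad t_k=t_{k+1}+\rho^{-k}s_+,\qquad\zeta_k=Ze^{\lambda s_+}.$$
Then $S-5\le s_+\le S$ and $|\zeta_k|=\eta$. Since $s_+$ is a continuous real function of the seed, $\zeta_k$ has winding number one.

**Step 5: the moments.** Let $\tau=s-s_+\le0$. Then $Ze^{\lambda s}=\zeta_ke^{\lambda\tau}$ and $E\le2\eta e^{\sigma\tau}$. Integrating (4.15) gives
$$|\alpha-Ze^{\lambda s}|\lesssim\int_s^Se^{\sigma(s-s')}m\,ds'+o(1)E+E^{3/2}.$$
The integral is $O(ED)$, by the second bound of (4.11) for $s\le0$ and by the third for $s>0$. Since $\sigma-\frac1{20}>\frac15$, estimate (3.4) similarly gives $|M_2(W_k)-\beta\alpha|\lesssim ED+o(1)E+E^{3/2}$. With (4.13), we conclude that
$$|M_2(W_k)-\beta\zeta_ke^{\lambda\tau}|+|M_2(\Theta_k)|\lesssim E\big(D+E^{1/2}+o(1)\big).\tag{4.17}$$

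As $\sigma-\sigma'\le\frac1{20}$,
$$e^{\sigma\tau}D(s)\le e^{\sigma'\tau}e^{-(\sigma-\sigma')s_+}=o(1)e^{\sigma'\tau}.$$
Thus (4.17) gives the second line of (4.5), for $\eta$ small. The third line follows from $|M_n(\Xi_k)|\lesssim3^nX_k+12^nm\lesssim12^nE$.

The support condition follows from (B1). Finally, $M_1(\Xi_k)=0$ at $t=0$. So (4.7), (4.9) and (4.10) give $|M_1(\Xi_k)|\lesssim E/(\varepsilon k^2)$, which proves the first line of (4.5). ∎

### 4.3. Proof of Theorem 4.1

Put $t_k^*=\sum_{l=k}^\infty\rho^{-l}(S_l-6)$. For large $N$, Proposition 4.2 gives
$$\tau_*:=\rho^k(t_k^*-t_k)\in[-6/\varepsilon,0].$$
At time $t_k^*$ we have $s\ge12\log k-6/\varepsilon$, so $D=o(1)$.

Expand the square in the definition of $Y$. Since $H$ is radial, $\int(H+W_k)=0$ and $\|H+W_k\|_1=\|H\|_1$, we get
$$Y(H+W_k)=\|H\|_1M_2(W_k)+O(X_k^2).$$
For even $k$, (4.17) therefore yields
$$Y(\xi_k(t_k^*))=\rho^{2k}r_k^6\|H\|_1\,\beta\zeta_ke^{\lambda\tau_*}\big(1+O(\eta^{1/2})+o(1)\big).$$
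The relative error is at most $\frac12$, and $\tau_*$ is a continuous real function of the seed with values in $[-6/\varepsilon,0]$. Both conclusions follow. ∎

## 5. Proofs of Theorems A and D

Define $\xi^{(n)}=\sum_{j\ge n}\xi_j^0$, with no seed. The supports of the terms accumulate only at the origin, and
$$\|\xi_j^0\|_p\lesssim\rho^j(j!)^{-2/p},\qquad\|\xi_j^0\|_{H^s}\lesssim\rho^j(j!)^{s-1}\quad(0\le s<1).$$
So $\xi^{(n)}$ has the stated regularity and tends to zero in the stated spaces.

**Proof of Theorem A.** Take $k_0=n$. Let $u_0^N,h_b^N$ be the mollifications of $u_0,h_b$ at scale $1/N$. By [DZ], there is a global smooth solution $(u,h)=(u^{N,\zeta},h^{N,\zeta})$ with datum
$$\Big(u_0^N,\ h_b^N+\frac\nu{2\chi}\sum_{j=n}^N\xi_j^\zeta(0)\Big).$$
As $N\to\infty$, these data converge in $L^2$ to the datum of the theorem, uniformly in $\zeta$.

*These solutions form an admissible loop after a change of time.* Let $\xi=\sum_j\xi_j$ be transported by $u$. By (2.2)–(2.4),
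$$\|\omega(t)-e^{-bt}\xi(t)\|_{L^2\cap L^\infty}\le Ct^{-1/2}\qquad(0<t\le1).\tag{5.1}$$
The constant does not depend on $n,N,\zeta$, because $\|\xi(0)\|_2\le1$ for large $n$.

Put $t'=(1-e^{-bt})/b\le t$. In this time variable, $\xi$ is transported by $e^{bt}u$. By (5.1) and the Calderón–Zygmund inequality, $\mathbf e=e^{bt}u-K*\xi$ satisfies $\|\nabla\mathbf e\|_p\le Cp\,(t')^{-1/2}$ for all $p\ge2$. Morrey's inequality with $p=\max(4,\log|x-x'|^{-1})$ gives (4.1), with $\Lambda$ independent of $n,N,\zeta$.

For fixed $N$, the energy estimate for a difference of smooth solutions shows that $\zeta\mapsto u^{N,\zeta}$ is continuous into $L^\infty(0,1;L^2)$. For divergence-free $v$ we have
$$\|v\|_\infty^2\lesssim\|v\|_2\|\operatorname{curl}v\|_\infty.\tag{5.2}$$
Together with (5.1), this gives continuity into $L^1(0,1;L^\infty)$. So Theorem 4.1 applies on $0\le t'\le(1-e^{-b})/b$ for all large $n$.

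*Passage to the limit.* Given $T$, choose an even $k\ge n$ such that $t_k^*$ corresponds to an original time $t^*<T$. Fix a direction $\varsigma\in S^1$. A curve with winding number one meets every ray from the origin. Hence, for each large $N$, there is a seed $\zeta^{(N)}$ with
$$Y(\xi_k(t^*))\in\varsigma\,[c_k,\infty).$$
By compactness, a subsequence of the corresponding solutions converges to a Leray solution $(u_\varsigma,h_\varsigma)$ with the required datum.

The approximating velocities are bounded in $L^1(0,1;L^\infty)$, by (5.1) and $\|u\|_\infty\lesssim\|u\|_2+\|\omega\|_4$. Thus $\xi_k$ and $|\xi_k|$ are uniformly bounded solutions of the transport equation, supported in a fixed ball. At every time they converge weakly to the solutions $f_1,f_2$ of
$$\partial_tf+u_\varsigma\cdot\nabla f=0$$
with data $\xi_k^0$ and $|\xi_k^0|$, which are unique by Lemma 2.1. Since $Y$ is a polynomial in the moments of $\xi_k$ and $|\xi_k|$,
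$$\iint(\bar x-\bar x')^2f_1(t^*,x)f_2(t^*,x')\,dx\,dx'\in\varsigma\,[c_k,\infty).$$
The left side is determined by the restriction of $u_\varsigma$ to $[0,t^*]$. Different directions $\varsigma$ therefore give different velocities on $[0,T]$.

The energy equality is [BBIP, Proposition 2.5]. The $L^p$ bounds on $h$ follow from (2.4). ∎

**Proof of Theorem D.** Approximate $\omega_b$ in $L^1$ by functions $\omega_b^N\in C_c^\infty$ that are bounded in $L^\infty$. Solve the Euler equation with datum $\omega_b^N+\sum_{j=n}^N\xi_j^\zeta(0)$.

Then $\omega-\xi$ is transported, so it is uniformly bounded in $L^1\cap L^\infty$. Hence $\mathbf e=K*(\omega-\xi)$ satisfies (4.1) on $[0,1]$, with $\Lambda$ depending only on $\omega_b$. Continuity in the seed follows as above, since differences of velocities lie in $L^2$. The vorticities are uniformly bounded in each $L^p$, $p<\infty$, so the velocities are compact in $L^2_{\rm loc}$. The preceding passage to the limit applies unchanged. ∎

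## 6. Proof of Theorem B

Existence is proved in [BBIP]. Let $(u,h)$ and $(\tilde u,\tilde h)$ be Leray solutions with the given datum, and fix $T$. Apply (2.2)–(2.4) with $\xi=0$, and then (5.2). On $(0,T]$, both solutions satisfy
$$\|h\|_{L^2\cap L^\infty}\le C,\qquad\|\nabla u\|_p\le Cp\,t^{-1/2}\quad(p\ge2),\qquad\|u\|_\infty\le Ct^{-1/4}.$$

Put $v=u-\tilde u$ and $\psi=(1-\Delta)^{-1}(h-\tilde h)$, so that $\|\nabla\psi\|_\infty\le C$. The time derivatives of $v$ and $h-\tilde h$ lie in $L^2(0,T;H^{-1})$. We may therefore test the difference equations with $(1-\Delta)^{-1}v$ and $\psi$:
$$\tfrac12\tfrac d{dt}\|v\|_{H^{-1}}^2+\nu\|v\|_2^2\le\nu\|v\|_{H^{-1}}^2+C\|v\|_2\big(\|\psi\|_{H^1}+t^{-1/4}\|v\|_{H^{-1}}\big),$$
$$\tfrac12\tfrac d{dt}\|\psi\|_{H^1}^2\le\int|\nabla u||\nabla\psi|^2+C\|v\|_2\|\nabla\psi\|_2 .$$
The second line uses $\int(\psi-\Delta\psi)\,u\cdot\nabla\psi=\int\partial_i\psi\,\partial_iu_j\,\partial_j\psi$ and the boundedness of $\tilde h$. By Hölder's inequality, its integral term is at most $Cp\,t^{-1/2}\|\nabla\psi\|_2^{2-2/p}$.

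Hence the bounded function $\mathcal D=\|v\|_{H^{-1}}^2+\|\psi\|_{H^1}^2$ satisfies $\mathcal D'\le Cp\,t^{-1/2}\mathcal D^{1-1/p}$ and $\mathcal D(0)=0$. It follows that $\mathcal D(t)\le(2C\sqrt t)^p$. Letting $p\to\infty$ gives $\mathcal D=0$ on an interval of fixed length, and iteration gives uniqueness.

Density of the non-uniqueness data follows from Theorem A. For meagreness, choose a dense sequence $(\phi_i)$ in $L^2_\sigma\times L^2$. Define the distance between two solutions $z,\tilde z$ by
$$\sum_i2^{-i}\min\Big(1,\ \sup_{t\le i}|\langle z(t)-\tilde z(t),\phi_i\rangle|\Big).$$
By the compactness property, the diameter of the set of Leray solutions is an upper semicontinuous function of the datum. Its zero set is therefore a $G_\delta$. This set is dense by the uniqueness just proved. ∎

## 7. Proof of Theorem C

Lemma 2.1 applies, since $\|u\|_4\lesssim\|\omega\|_{4/3}$ and $\|\nabla u\|_2=\|\omega\|_2$. Constants may now depend on the data and on $\mu,\chi$.

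**Decay.** Put
$$\mathcal E=b\|g\|_2^2+a\|\theta\|_2^2,\qquad\mathcal F=a\nu\|\nabla\theta\|_2^2+\|a\theta-bg\|_2^2 .$$
For smooth drift, (2.1) gives $\mathcal E'=-2\mathcal F$. This is the enstrophy identity of [BBIP]. Nash's inequality $\|\theta\|_2^2\lesssim\|\theta\|_1\|\nabla\theta\|_2$ and (2.2) give
$$\mathcal E\lesssim\|\theta\|_2^2+\|a\theta-bg\|_2^2\lesssim\mathcal F^{1/2}.$$
Integrate the resulting differential inequality and pass to the limit as in Section 2. We obtain
$$\mathcal E(t)+\int_t^\infty\mathcal F\lesssim t^{-1}.\tag{7.1}$$
Restarting the approximation at any time shows that $\mathcal E$ is nonincreasing.

**Tightness.** The function $\varrho=|g|+|\theta|$ satisfies $\partial_t\varrho+u\cdot\nabla\varrho\le\nu\Delta|\theta|$. By (2.2) and (7.1), $\|u\|_4\|\varrho\|_{4/3}\lesssim t^{-1/2}$. Testing with a cutoff gives
$$\int_{|x|>2R}\varrho(t)\le\int_{|x|>R}\varrho(0)+C\Big(\frac t{R^2}+\frac{\sqrt t}R\Big).\tag{7.2}$$
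Also $\int\omega(t)=\Gamma$ for all $t$.

**The scaling limit.** Write $f_\kappa(t,x)=\kappa^2f(\kappa^2t,\kappa x)$ and let $\kappa\to\infty$. Then
$$\partial_t\omega_\kappa+\operatorname{div}\big((K*\omega_\kappa)\omega_\kappa\big)=\nu\Delta\theta_\kappa .\tag{7.3}$$
Let $I\subset(0,\infty)$ be a compact interval. By (2.2) and (7.1), $\omega_\kappa$ is bounded in $L^\infty(I;L^1\cap L^2)$ and $\theta_\kappa$ is bounded in $L^2(I;H^1)$. Moreover,
$$\theta_\kappa-\frac\mu\nu\,\omega_\kappa=\frac{(a\theta-bg)_\kappa}{a+b}\to0\quad\text{in }L^2(I\times\mathbb R^2).\tag{7.4}$$

By (7.3), $\partial_t\omega_\kappa$ is bounded in $L^\infty(I;H^{-2})$. Along a subsequence, $\omega_\kappa(t)\rightharpoonup w(t)$ in $L^2$ for every $t>0$. By (7.2), fixed spatial mollifications of $\omega_\kappa$ converge strongly in $L^2(I\times\mathbb R^2)$. The $H^1$ bound and (7.4) control the mollification error. Thus $\omega_\kappa\to w$ in $L^2(I\times\mathbb R^2)$, and by interpolation in $L^2(I;L^{4/3})$. Passing to the limit in (7.3) gives
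$$\partial_tw+(K*w)\cdot\nabla w=\mu\Delta w .$$

The function $w(t)$ is bounded in $L^1$, and parabolic regularity gives $w\in C((0,\infty);L^1\cap L^\infty)$. By (7.2), $\int w(t)=\Gamma$ and
$$\int_{|x|>2R}|w(t)|\lesssim t/R^2+\sqrt t/R.$$
Hence $w(t)\rightharpoonup\Gamma\delta_0$ as $t\to0$. By [GW, Proposition 1.3], the only solution of the Navier–Stokes vorticity equation with these properties is $w(t)=\Gamma\mathcal G_t$. In particular, the whole family converges.

**Convergence at a fixed time.** The functions $t\mapsto\kappa^2\mathcal E(\kappa^2t)$ are nonincreasing. They converge in $L^1_{\rm loc}(0,\infty)$ to the continuous function $\frac{ab}{a+b}\|w(t)\|_2^2$, so they also converge at $t=1$. Since $a\theta-bg=a(\omega-2h)$, we have the identity
$$(a+b)\mathcal E=ab\|\omega\|_2^2+a^2\|\omega-2h\|_2^2 .$$
Together with the weak convergence of $\omega_\kappa(1)$, this gives $\omega_\kappa(1)\to\Gamma\mathcal G_1$ and $(\omega-2h)_\kappa(1)\to0$ in $L^2$. By (7.2), both limits hold in $L^1$ as well. Taking $\kappa=\sqrt t$ proves the theorem. ∎
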